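\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=3cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\p}{\partial}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Complete bandgaps and localized modes for acoustic and electromagnetic waves at every contrast}
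\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A defect in a crystal can trap waves once the crystal has a complete bandgap. Rigorous constructions of such gaps in bubbly and dielectric crystals rely on a large contrast between the constituents, and computations for three-dimensional photonic crystals have pointed to a minimal ratio of refractive indices close to $1.9$. In this paper it is proved that there is no threshold. Any two distinct isotropic non-magnetic dielectrics, and any two distinct fluids, can be arranged into a three-dimensional periodic crystal with a complete bandgap. For small contrast, the relative width of the gap is at least a fixed power of the contrast. The method is to design a weak, rapidly oscillating microstructure which imitates, to high order, an operator whose variables separate. It follows that the two materials can always form a cavity with an exponentially localized mode, and that a generic measurable periodic arrangement of them has infinitely many bandgaps.
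\end{abstract}

\noindent\textbf{Mathematics Subject Classification.} 35P05, 35Q61, 35B27, 78A48.

\noindent\textbf{Keywords.} complete bandgap, photonic crystal, phononic crystal, low contrast, localized mode, Bethe--Sommerfeld property.

\section{Introduction}

A periodic medium has a complete bandgap if there is an interval of frequencies at which no wave propagates, whatever its direction and polarization. Most uses of photonic and phononic crystals start from such a gap: a point defect then acts as a cavity, and a line defect as a waveguide \cite{figotinklein,kleinkoines,photonic}. The first question about a given pair of materials is therefore whether they can be arranged so as to produce a complete gap at all.

For very different materials, much is known. Gaps open in high-contrast limits of scalar and two-dimensional models \cite{figotinkuchment,hempel}, and Filonov \cite{filonov} constructed piecewise constant permittivities and permeabilities for which the three-dimensional Maxwell operator has gaps. For bubbles in a liquid, the Minnaert resonance opens a subwavelength gap when the ratio $\delta$ of the densities is small \cite{bandgap}. Ammari, Fitzpatrick, Hiltunen and Yu \cite{defect} showed that changing the radius of one bubble then creates a localized mode in this gap. Gaps above the subwavelength range were obtained recently in \cite{fabry}, again as $\delta\to0$.

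For similar materials the situation is different. In one dimension any contrast is enough. In higher dimensions a weak modulation on a given lattice only stops waves travelling in particular directions, and these partial gaps do not overlap. For Maxwell's equations, the diamond structure of Ho, Chan and Soukoulis \cite{ho} needs a ratio of refractive indices of about $2$, and the numerical optimization in \cite{men} found complete gaps down to a ratio of about $1.9$. On the other hand, Maiwald et al.\ \cite{maiwald} have argued, on the basis of a heuristic estimate and simulations, that a superposition of many gratings should give a gap at any contrast. We know of no proof of this prediction, or of the existence of a threshold.

The closest rigorous result concerns Schr\"odinger operators. By a construction going back to Avila \cite{avila}, a small potential of long period on the line can have extremely narrow bands; see \cite{dirac} for Dirac operators. Damanik, Fillman and Gorodetski \cite{dfg} observed that sums of such potentials in the different coordinates have thin spectrum, and so have gaps, in every dimension. This idea applies to fluids with different bulk moduli, and we use it below. It depends, however, on an exact separation of variables. No such separation is available for non-magnetic Maxwell equations, where the polarizations are coupled and an isotropic layering does not reflect at Brewster's angle. The gaps in question are also much smaller than the square of the perturbation, so a first-order approximation by a separable problem is of no use.

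In this paper we prove that every pair of distinct materials admits a complete bandgap. This holds for non-magnetic dielectrics and for fluids in three dimensions, and for fluids with different bulk moduli in every dimension $d\ge2$ (Theorem \ref{thm:main}). In three dimensions we bound the relative width of the gap from below by a fixed power of the contrast. Cavities with exponentially localized modes therefore exist at every contrast (Corollary \ref{cor:cavity}). We also show that a generic measurable arrangement of the two materials has infinitely many gaps (Theorem \ref{thm:infinite}). Thus the Bethe--Sommerfeld property, which is known for smooth periodic Schr\"odinger operators \cite{parnovski} and for a class of separable photonic crystals \cite{vorobets}, fails for two-phase crystals with unrestricted geometry.

The proof starts from a separable operator on vector fields, obtained from Witten's deformation of the exterior derivative \cite{witten}. This operator has a gap, but it is not of the physical form. The main step is to show that a weak anisotropic microstructure can imitate it. The correction terms in a two-scale expansion \cite{bakhvalov} are usually regarded as errors. We prove that, up to a fixed high order, they can be prescribed freely near an isotropic reference value. This gives an accuracy better than the size of the gap. Classical homogenization then replaces the anisotropic medium by a mixture of the two given materials.

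Section \ref{sec:prelim} fixes the setting and collects facts on homogenization and on reflecting walls. Section \ref{sec:model} constructs the separable operator. In Section \ref{sec:micro} we design the microstructure and prove that it has a bandgap. Section \ref{sec:two} contains the results for two-phase crystals, and Section \ref{sec:conclusion} lists some questions left open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Two-phase crystals and bandgaps}

We consider the acoustic equation
\begin{equation}\label{eq:ac}
\nabla\cdot\rho^{-1}\nabla u+\frac{\omega^2}{\kappa}u=0\quad\text{in }\R^d,
\end{equation}
and Maxwell's equations for a non-magnetic medium,
\begin{equation}\label{eq:em}
\nabla\times\nabla\times E=\omega^2\epsilon E\quad\text{in }\R^3.
\end{equation}
The coefficients are real, measurable, $L\Z^d$-periodic, and bounded above and below by positive constants. In intermediate steps $\rho$ and $\epsilon$ may be symmetric matrices. A field $u$ is $\alpha$-quasi-periodic if $e^{-i\alpha\cdot x}u$ is periodic. A frequency $\omega>0$ is \emph{propagating} if the equation has a non-trivial $\alpha$-quasi-periodic solution for some $\alpha\in\R^d$. A \emph{complete bandgap} is an interval of positive length containing no propagating frequency.

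By Floquet theory \cite{photonic}, the propagating frequencies form the positive spectrum of the self-adjoint operator
\begin{equation}\label{eq:M}
M(u,v)=(-i\kappa\nabla\cdot v,\,-i\rho^{-1}\nabla u),\qquad\text{or}\qquad
M(E,H)=(i\epsilon^{-1}\nabla\times H,\,-i\nabla\times E),
\end{equation}
acting in $L^2$ with the weight $\mathrm{diag}(\kappa^{-1},\rho)$ or $\mathrm{diag}(\epsilon,1)$. We write $M_{\rm per}$ for the same operator on a period cube with periodic boundary conditions. By the min-max principle, if $L=1$ then $M_{\rm per}$ has at most $C(1+\omega)^d$ eigenvalues in $(0,\omega]$, where $C$ depends only on $d$ and the bounds on the coefficients.

A \emph{two-phase crystal} is given by a periodic measurable set $\Omega$. The coefficients take the positive scalar values $(\rho_1,\kappa_1)$, or $\epsilon_1$, in $\Omega$, and $(\rho_2,\kappa_2)$, or $\epsilon_2$, outside $\Omega$. The \emph{contrast} is
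$$
\eta=\frac{|c_1-c_2|}{c_1+c_2},
$$
where $c_j=\epsilon_j$ for dielectrics, $c_j=\rho_j$ for fluids with $\rho_1\ne\rho_2$, and $c_j=\kappa_j$ for fluids with $\rho_1=\rho_2$.

Below, $b$ and $h$ are small parameters, and the positive constants $c,C$ do not depend on $b$, $h$, $L$ or $\alpha$. Norms of quasi-periodic fields are taken over one period cube.

\subsection{Homogenization of two-phase media}

We use $H$-convergence as presented in \cite{allaire,tartar}. It is a local notion, and it is implied by $L^1$ convergence of uniformly elliptic coefficients. We need the following standard consequence of the div-curl lemma. Suppose that $a_n$ $H$-converges to $a$, that $e_n\rightharpoonup e$ in $L^2_{\rm loc}$, and that $\mathrm{curl}\,e_n$ and $\nabla\cdot(a_ne_n)$ are precompact in $H^{-1}_{\rm loc}$. Then
\begin{equation}\label{eq:divcurl}
a_ne_n\rightharpoonup ae\quad\text{in }L^2_{\rm loc},\qquad a_ne_n\cdot\overline{e_n}\to ae\cdot\overline e\quad\text{in distributions}.
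\end{equation}

Let $0<a_1<a_2$ and $\theta\in(0,1)$. Denote by $a^-$ and $a^+$ the harmonic and arithmetic means of $a_1,a_2$ with weights $\theta,1-\theta$. Let $G_\theta$ be the set of real symmetric matrices whose eigenvalues $\lambda_1,\dots,\lambda_d$ lie in $[a^-,a^+]$ and satisfy
$$
\sum_j\frac1{\lambda_j-a_1}\le\frac1{a^--a_1}+\frac{d-1}{a^+-a_1},\qquad
\sum_j\frac1{a_2-\lambda_j}\le\frac1{a_2-a^-}+\frac{d-1}{a_2-a^+}.
$$
The next theorem is due to Murat and Tartar and to Lurie and Cherkaev.

\begin{thm}[{\cite[Chapter 2]{allaire}}]\label{thm:G}
Let $\theta(x)$ and $a(x)$ be measurable on a cube, with $a(x)\in G_{\theta(x)}$ almost everywhere. Then there are indicator functions $\chi_n$ such that $\chi_n\to\theta$ weakly-$*$ and $(a_1\chi_n+a_2(1-\chi_n))I$ $H$-converges to $a$.
\end{thm}

Take $d\ge2$, $\theta=1/2$ and $\bar a=(a^-+(d-1)a^+)/d$. By strict convexity, $\bar aI$ satisfies all the inequalities strictly. Hence there is $r_0>0$ such that
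\begin{equation}\label{eq:ball}
a\in G_\theta\quad\text{whenever}\quad |a-\bar aI|\le r_0\bar a\ \text{ and }\ |\theta-1/2|\le r_0.
\end{equation}
If $a_1,a_2$ have small contrast $\eta$, then also
\begin{equation}\label{eq:ball2}
a\in G_{1/2}\quad\text{whenever}\quad |a-\bar aI|\le c\eta^3\bar a.
\end{equation}
Indeed, normalize $a_1=1-\eta$ and $a_2=1+\eta$, so that $a^+-a^-=\eta^2$. On $[a^-,a^+]$, the functions $(\lambda-a_1)^{-1}$ and $(a_2-\lambda)^{-1}$ have first derivatives of order $\eta^{-2}$ and second derivatives of order $\eta^{-3}$. At $\bar aI$ the two inequalities therefore hold with a margin of order $\eta$, and they survive a change of the eigenvalues by $c\eta^3$.

\begin{lem}\label{lem:stable}
Consider a sequence of media with a common period and common bounds. Assume that $\epsilon^{(n)}$ $H$-converges to $\epsilon$, or that $(\rho^{(n)})^{-1}$ $H$-converges to $\rho^{-1}$ and $1/\kappa^{(n)}\to1/\kappa$ weakly-$*$. If a compact set $F\subset(0,\infty)$ contains no propagating frequency of the limit medium, the same is true for the $n$th medium when $n$ is large.
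\end{lem}

\begin{proof}
Otherwise there is a subsequence of $\alpha_n$-quasi-periodic solutions with $\omega_n\to\omega\in F$ and $\alpha_n\to\alpha$.

In the acoustic case normalize $\|u_n\|=1$. The $u_n$ are bounded in $H^1_{\rm loc}$, so a subsequence converges in $L^2_{\rm loc}$ to an $\alpha$-quasi-periodic $u\neq0$. By \eqref{eq:divcurl} with $e_n=\nabla u_n$, the function $u$ solves the limit equation.

In the electromagnetic case normalize the integral of $\epsilon^{(n)}E_n\cdot\overline{E_n}$ over a period to be $1$. Then $E_n$ and $\nabla\times E_n$ are bounded in $L^2_{\rm loc}$, and $\nabla\cdot(\epsilon^{(n)}E_n)=0$. By \eqref{eq:divcurl}, a weak limit $E$ solves the limit equation. Test the second limit in \eqref{eq:divcurl} with a function in $C_c^\infty$ whose lattice translates sum to $1$. This shows that $E\ne0$.

In both cases $\omega$ is propagating for the limit medium, a contradiction.
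\end{proof}

\subsection{Reflecting walls}

The following lemma is an elementary estimate of Combes--Thomas type \cite{combes}. It applies to the operators \eqref{eq:M} and to the Dirac operator of Section \ref{sec:model}. Besides self-adjointness and periodicity, it uses only that $\|[M,\zeta]U\|\le C\||\nabla\zeta|\,U\|$ for Lipschitz functions $\zeta$.

\begin{lem}\label{lem:wall}
Let $Y$ be a period cube, $0<\ell\le L/4$ and $r\in\mathbb N$. Assume that $(M-\omega)U=0$ has a non-trivial quasi-periodic solution, and that
$$
\|(M-\omega)V\|_{L^2(\R^d)}\ge g\|V\|_{L^2(\R^d)}
$$
for every $V$ in the domain of $M$ supported within distance $\ell$ of $\p Y$. If $g\ell\ge C_r$, then
$$
\dist(\omega,\sigma(M_{\rm per}))\le C_r\ell^{-1}(g\ell)^{-r}.
$$
\end{lem}

\begin{proof}
Normalize $\|U\|_{L^2(Y)}=1$, and let $S_j=\{x:\dist(x,\p Y)\le2^{-j}\ell\}$. Choose $\zeta_j$ equal to $1$ on $S_{j+1}$ and supported in $S_j$, with $|\nabla\zeta_j|\le2^{j+1}/\ell$. Since $(M-\omega)(\zeta_jU)=[M,\zeta_j]U$, we have
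$$
\|U\|_{L^2(S_{j+1})}\le C_r(g\ell)^{-1}\|U\|_{L^2(S_j)},\qquad 0\le j<r.
$$
As $|U|$ is periodic, $\|U\|_{L^2(S_0)}\le C$, and so $\|U\|_{L^2(S_r)}\le C_r(g\ell)^{-r}$. The restriction $V$ of $(1-\zeta_r)U$ to $Y$ vanishes near $\p Y$, and hence belongs to the domain of $M_{\rm per}$. It satisfies $\|V\|\ge1/2$ and $\|(M_{\rm per}-\omega)V\|\le C_r\ell^{-1}(g\ell)^{-r}$. The spectral theorem gives the result.
\end{proof}

\section{A separable operator with a bandgap}\label{sec:model}

\subsection{Narrow bands in one dimension}

For a real function $\phi$ on $\R$, define
$$
\D_\phi=\begin{pmatrix}-i\p_t&\phi\\ \phi&i\p_t\end{pmatrix}\quad\text{in }L^2(\R;\mathbb C^2).
$$
Its spectrum is symmetric about $0$. Its square is unitarily equivalent to the direct sum of $-\p_t^2+\phi^2+\phi'$ and $-\p_t^2+\phi^2-\phi'$. We put
$$
\Sigma_d=\sigma(\D_\phi^2)+\dots+\sigma(\D_\phi^2)\qquad(d\text{ terms}).
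$$
The next lemma is a quantitative form of the constructions in \cite{avila,dfg,dirac}.

\begin{lem}\label{lem:1d}
Fix $d\ge1$. For small $b>0$ and any $L\in[40b^{-3},80b^{-3}]$, there is a smooth $L$-periodic $\phi$, with $\|\phi^{(s)}\|_\infty\le C_sb$ for all $s\ge0$, which has the following property. Every interval of length $b$ in $[1/2,2]$ contains a point $\lambda_0$ such that
$$
\dist(\lambda_0,\Sigma_d)\ge cb^{3d+1}.
$$
\end{lem}

\begin{proof}
We first build a reflector for a single wavenumber. Let $k\ge2b$ and $\psi(t)=2b\cos(2kt)$. For $w\in C_c^\infty(\R;\mathbb C^2)$, write
$$
w=(e^{ikt}w_1,e^{-ikt}w_2),\qquad f=(\D_\psi-k)w=(e^{ikt}f_1,e^{-ikt}f_2).
$$
With $z=b(1+e^{-4ikt})$ we have $-iw_1'+zw_2=f_1$ and $iw_2'+\bar zw_1=f_2$. Therefore
$$
(w_1\overline{w_2})'=-iz|w|^2+i(f_1\overline{w_2}+w_1\overline{f_2}),\qquad \big|(|w|^2)'\big|\le4b|w|^2+2|f||w|.
$$
Integrating the first identity gives $|\int z|w|^2|\le\|f\|\|w\|$. Taking the real part and integrating by parts, we obtain
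$$
b\|w\|^2\le\|f\|\|w\|+\frac b{4k}\int\big|(|w|^2)'\big|\le\frac54\|f\|\|w\|+\frac b2\|w\|^2.
$$
Thus $\dist(k,\sigma(\D_\psi))\ge2b/5$. For the constant $\psi=3b$, the spectrum of $\D_\psi$ does not meet $(-3b,3b)$. Using this constant and a grid of wavenumbers of spacing $b/5$, we get at most $16/b$ functions $\psi_j$ such that each $k\in[0,3]$ is at distance at least $b/5$ from one of the sets $\sigma(\D_{\psi_j})$.

Next we put the reflectors in series. Let $\ell=b^{-2}$. Choose disjoint intervals of length $2\ell+2$ in one period, one for each $j$. On the $j$th interval, let $\phi$ be $\psi_j$ multiplied by a smooth cutoff which equals $1$ on the middle part of length $2\ell$. Put $\phi=0$ on the rest of the period. The derivative bounds are then clear.

Let $k\in\sigma(\D_\phi)\cap[0,3]$. Take a period $Y$ whose endpoints are centres of reflectors for $k$. Lemma \ref{lem:wall}, with $g=b/5$ and $r=3d$, shows that $k$ lies within $Cb^{3d+2}$ of an eigenvalue of $(\D_\phi)_{\rm per}$. By comparison with $\phi=0$, there are at most $CL$ such eigenvalues in $[-4,4]$.

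It follows that $\Sigma_d\cap[0,9]$ lies within $Cb^{3d+2}$ of a set of at most $Cb^{-3d}$ points. Every interval of length $b$ contains a point at distance at least $cb^{3d+1}$ from this finite set, which proves the lemma.
\end{proof}

\subsection{The operator on vector fields}

Let $d=3$, and let $\phi$ be as in Lemma \ref{lem:1d}. Put $\p_j^\phi=\p_j+\phi(x_j)$ and $\nabla^\phi=(\p_1^\phi,\p_2^\phi,\p_3^\phi)$. On vector fields, define
$$
X_\phi=(\nabla^\phi\times)^*(\nabla^\phi\times),\qquad Y_\phi=\nabla^\phi(\nabla^\phi)^*,\qquad H_\phi=X_\phi+Y_\phi.
$$
These operators are real and formally self-adjoint. For $\phi=0$ they reduce to $\nabla\times\nabla\times$, $-\nabla\nabla\cdot$ and $-\Delta$.

The $\p_j^\phi$ commute with each other, so $X_\phi Y_\phi=Y_\phi X_\phi=0$. Moreover, $\p_j^\phi$ commutes with $(\p_l^\phi)^*$ for $j\ne l$, so the off-diagonal entries of $H_\phi$ cancel. The $j$th diagonal entry is
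$$
\p_j^\phi(\p_j^\phi)^*+\sum_{l\ne j}(\p_l^\phi)^*\p_l^\phi=-\Delta+\sum_l\phi(x_l)^2+\phi'(x_j)-\sum_{l\ne j}\phi'(x_l).
$$
The variables separate, and therefore $\sigma(H_\phi)\subset\Sigma_3$.

Fix $\alpha\in\R^3$. On $\alpha$-quasi-periodic fields, $H_\phi$ has discrete spectrum, with smooth eigenfields, and it commutes with $X_\phi$ and $Y_\phi$. Hence there is an orthonormal basis of smooth fields $e$, each of which satisfies, for some $\lambda\in\Sigma_3$,
\begin{equation}\label{eq:basis}
X_\phi e=\lambda e,\quad Y_\phi e=0,\qquad\text{or}\qquad X_\phi e=0,\quad Y_\phi e=\lambda e.
\end{equation}
Let $Q$ be the spectral projection of $H_\phi$ onto $[0,9]$ in this space. The operator $H_\phi+\Delta$ is a multiplication operator with uniformly bounded derivatives. Induction on $s$ therefore gives
\begin{equation}\label{eq:reg}
\|u\|_{H^s}\le C_s\|u\|\qquad\text{for }u=Qu.
\end{equation}

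\section{Bandgaps in weakly modulated media}\label{sec:micro}

\subsection{Problem formulation}

We treat the two kinds of waves together. Let
$$
(A_\phi,B_\phi)=(X_\phi,Y_\phi)\ \text{ in the electromagnetic case},\qquad (A_\phi,B_\phi)=(Y_\phi,X_\phi)\ \text{ in the acoustic case},
$$
and write $A,B$ for these operators when $\phi=0$. We look for a real symmetric matrix field $m$, close to $I$, for which the equation
\begin{equation}\label{eq:common}
Av=\omega^2mv\quad\text{in }\R^3
\end{equation}
has no non-trivial quasi-periodic solution when $\omega$ is near $1$. In the electromagnetic case, this is \eqref{eq:em} with $\epsilon=m$. In the acoustic case, a non-trivial solution $u$ of \eqref{eq:ac} with $\rho=m$ and $\kappa=1$ gives the non-trivial solution $v=m^{-1}\nabla u$ of \eqref{eq:common}.

Let $D=-i\nabla$, and denote the symbols of $A$ and $B$ by $A(p)$ and $B(p)$. The orthogonal projection onto $\ker A(p)$ is $\Pi(p)=B(p)/|p|^2$. It equals $pp^T/|p|^2$ or $I-pp^T/|p|^2$. For $|p|>h$,
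\begin{equation}\label{eq:G}
\big(h^{-2}A(p)-I\big)^{-1}=-\Pi(p)+\frac{h^2}{|p|^2-h^2}\big(I-\Pi(p)\big).
\end{equation}

\subsection{Choice of the microstructure}

Fix $N=41$. Let $\V$ be the real vector space of polynomials $P(K)$, $K\in\R^3$, of degree at most $N$, which take values in the Hermitian $3\times3$ matrices and satisfy $P(-K)=\overline{P(K)}$. These are the symbols of the real, formally self-adjoint, constant coefficient operators of order at most $N$.

For $q\in\R^3\setminus\{0\}$ and a complex symmetric matrix $T$, let $J(q,T)\in\V$ be the Taylor polynomial of degree $N$, at $K=0$, of
$$
T^*\Pi(q+K)T+T\Pi(q-K)T^*.
$$
As we shall see, $J(q,T)$ describes the leading effect on slowly varying fields of the grating $Te^{iq\cdot x/h}+\overline Te^{-iq\cdot x/h}$. We postpone the proof of the next lemma to Subsection \ref{sub:span}.

\begin{lem}\label{lem:span}
There are vectors $q_1,\dots,q_n\in\mathbb Q^3\setminus\{0\}$, with $q_i\ne\pm q_j$ for $i\ne j$, and complex symmetric matrices $T_1,\dots,T_n$, such that the polynomials $J_i=J(q_i,T_i)$ have the following properties.
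\begin{itemize}
\item[(i)] They span $\V$.
\item[(ii)] Their sum is isotropic:
$$
P_0(K):=\sum_iJ_i(K)=c_0I+f(A(K))+g(B(K)),
$$
where $c_0\in\R$, and $f,g$ are real polynomials with $f(0)=g(0)=0$.
\end{itemize}
\end{lem}

We fix these data, together with a positive integer $\nu$ such that all $\nu q_i\in\Z^3$. From now on the period $L$ is a multiple of $2\pi\nu h$. The medium will have the form
\begin{equation}\label{eq:medium}
m=I+W,\qquad W(x)=\sum_i\big(h+h^2s_i(x)\big)\Big(T_ie^{iq_i\cdot x/h}+\overline{T_i}e^{-iq_i\cdot x/h}\Big),
\end{equation}
where the real functions $s_i$ are still to be chosen.

\subsection{The effective operator}

Call an $h$-dependent family of smooth $L\Z^3$-periodic functions \emph{admissible} if each of its derivatives, including that of order zero, is bounded uniformly in $x$ and $h$. For $w\ge0$, let $\O^w$ and $\N$ be the classes of operators
$$
h^w\sum_\beta a_\beta(x)(hD)^\beta\qquad\text{and}\qquad h^N\sum_\beta a_\beta(x)D^\beta,
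$$
respectively. Here the matrices $a_\beta$ are admissible, and the sums run over finite sets independent of $h$.

We use the following elementary rules.
\begin{itemize}
\item We have $\O^w\O^{w'}\subset\O^{w+w'}$, and commuting $hD$ with an admissible coefficient gains a factor $h$.
\item The class $\N$ contains $\O^N$, as well as every term of an operator in $\O^w$ with $|\beta|>N$.
\item The class $\N$ is stable under composition with $\O^0$. All the classes are stable under formal adjoints and complex conjugation.
\end{itemize}

\begin{prop}\label{prop:imitate}
Let $\E_*$ be a real, formally self-adjoint differential operator with
$$
\E_*-h^2P_0(hD)\in\O^3.
$$
Then there are admissible real $s_i$, an integer $s$, and a linear map $\T$ on smooth $\alpha$-quasi-periodic fields, such that the medium \eqref{eq:medium} satisfies
\begin{equation}\label{eq:imitate}
\|\T u\|\le C\|u\|_{H^s},\qquad \big\|(A-m)\T u-(A-I+\E_*)u\big\|\le Ch^N\|u\|_{H^s}.
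\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: elimination of the fast oscillations.} For the moment let the $s_i$ be arbitrary admissible real functions. We work with finite sums $\sum_qe^{iq\cdot x/h}u_q(x)$, where $q$ lies in the lattice generated by the $q_i$. We keep track of the components $u_q$ formally, and write $\langle\,\cdot\,\rangle$ for the component $q=0$. On the component $q$, the operator $A$ acts as $h^{-2}A(q+hD)$. Multiplication by $W$ shifts the index by $\pm q_i$, with coefficients $W_{\pm q_i}\in\O^1$ satisfying $W_{-q}=W_q^*=\overline{W_q}$.

For $q\ne0$, let $G_q(K,h)$ be the Taylor polynomial of total degree $N+2$, at $(K,h)=(0,0)$, of the right-hand side of \eqref{eq:G} with $p=q+K$. Every monomial of $(A(q+K)-h^2I)G_q-h^2I$ has degree at least $N+3$. Hence
\begin{equation}\label{eq:parametrix}
\big(h^{-2}A(q+hD)-I\big)G_q(hD,h)-I\in\N.
\end{equation}
Let $\G$ act as $G_q(hD,h)$ on each component $q\neq0$, and as zero on the component $q=0$. Regard $u$ as having only the component $q=0$, and put
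$$
\T u=\sum_{j=0}^N(\G W)^ju.
$$
Only finitely many $q$ occur, so the first bound in \eqref{eq:imitate} holds. By \eqref{eq:parametrix}, $(A-I)\G$ is the projection onto the components $q\neq0$, up to operators in $\N$. Subtracting $W\T u$ from $(A-I)\T u$ therefore gives
\begin{equation}\label{eq:effective}
(A-m)\T u=(A-I+\E[s])u+\sum_qe^{iq\cdot x/h}R_qu,\qquad \E[s]:=-\sum_{j=1}^{N-1}\big\langle W(\G W)^j\big\rangle,
\end{equation}
with finitely many $R_q\in\N$. Here we used $\langle W\rangle=0$, and that the components of $W(\G W)^N$ belong to $\O^{N+1}\subset\N$.

The matrices $G_q(K,h)$ are real and symmetric, and $G_{-q}(K,h)=G_q(-K,h)$. Together with the symmetries of $W_q$, this shows that $\E[s]$ is real and formally self-adjoint.

\smallskip
\emph{Step 2: dependence on the amplitudes.} Since $q_i\ne\pm q_j$ for $i\ne j$, the term $-\langle W\G W\rangle$ contains no interaction between different gratings. Write $t_i=h+h^2s_i$. This term is then
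$$
-\sum_it_i\Big(T_i^*G_{q_i}(hD,h)T_i+T_iG_{-q_i}(hD,h)T_i^*\Big)t_i.
$$
By \eqref{eq:G}, the bracket equals $-J_i(hD)$ modulo $\O^2+\N$. The other terms in $\E[s]$ contain at least three factors $W$. Consequently
\begin{equation}\label{eq:base}
\E[0]-h^2P_0(hD)\in\O^3+\N.
\end{equation}
Now replace $s_i$ by $s_i+h^j\sigma_i$, with $j\ge0$ and $\sigma_i$ real and admissible. Then $t_i$ changes by $h^{j+2}\sigma_i$, and the terms with at least three factors $W$ change by an element of $\O^{j+4}$. Hence
\begin{equation}\label{eq:linear}
\E[s+h^j\sigma]-\E[s]-2h^{j+3}\sum_i\sigma_i(x)J_i(hD)\in\O^{j+4}+\N.
\end{equation}

\smallskip
\emph{Step 3: successive corrections.} We claim that for each $j\ge0$ there are admissible real $s_i$ with
$$
R:=\E_*-\E[s]\in\O^{j+3}+\N.
$$
For $j=0$, take $s=0$ and use \eqref{eq:base}. Assume the claim for $j$. Modulo $\N$, the operator $R$ equals an operator $Z\in\O^{j+3}$ of order at most $N$. Since $R$ is real and formally self-adjoint, we may replace $Z$ by $\frac14(Z+Z^*+\overline Z+\overline Z^*)$. Moving the coefficients to the left, we obtain
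$$
R-h^{j+3}P(x,hD)\in\O^{j+4}+\N,
$$
where $P$ has admissible coefficients and $P(x,\cdot)\in\V$ for every $x$. By Lemma \ref{lem:span}(i), we can write $P(x,\cdot)=2\sum_i\sigma_i(x)J_i$, with real $\sigma_i(x)$ given by fixed linear functions of $P(x,\cdot)$. The $\sigma_i$ are admissible, and \eqref{eq:linear} proves the claim for $j+1$.

For $j=N-3$ we get $\E_*-\E[s]\in\N$. The second bound in \eqref{eq:imitate} now follows from \eqref{eq:effective}.
\end{proof}

\subsection{Opening of the bandgap}

We apply Proposition \ref{prop:imitate} to a function of the operators of Section \ref{sec:model}. Set $b=h^4$, and choose a multiple $L$ of $2\pi\nu h$ in $[40b^{-3},80b^{-3}]$. Let $\phi$ be given by Lemma \ref{lem:1d} with $d=3$, so that the functions $\phi(x_j)/b$ are admissible. Choose $\lambda_0$ with
\begin{equation}\label{eq:lambda}
|\lambda_0-(1-c_0h^2)|\le h^4,\qquad\dist(\lambda_0,\Sigma_3)\ge ch^{40}.
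\end{equation}
Define
$$
\L_*=A_\phi-\lambda_0I+h^2\Big(f(h^2A_\phi)-f(h^2\lambda_0)I+g(h^2B_\phi)\Big),\qquad \E_*=\L_*-(A-I).
$$
The terms with $f$ and $g$ absorb the isotropic contribution $P_0$ of the microstructure. Indeed, $A_\phi-A$ and $B_\phi-B$ are first-order operators with coefficients of size $h^4$, so they belong to $\O^3$. Since $P_0(hD)=c_0I+f(h^2A)+g(h^2B)$, we have
\begin{align*}
\E_*-h^2P_0(hD)={}&(A_\phi-A)+\big(1-c_0h^2-\lambda_0-h^2f(h^2\lambda_0)\big)I\\
&+h^2\big(f(h^2A_\phi)-f(h^2A)+g(h^2B_\phi)-g(h^2B)\big)\in\O^3.
\end{align*}
Let $m$ and $\T$ be given by Proposition \ref{prop:imitate}. Then $|m-I|\le Ch$.

Fix $\alpha\in\R^3$. The operator $\L_*$ is diagonal in the basis \eqref{eq:basis}. On the range of $Q$, each of its eigenvalues has one of the forms
$$
\lambda-\lambda_0+h^2\big(f(h^2\lambda)-f(h^2\lambda_0)\big)=(\lambda-\lambda_0)(1+O(h^4)),\qquad -\lambda_0+O(h^4),
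$$
with $\lambda\in\Sigma_3\cap[0,9]$. By \eqref{eq:lambda}, $\L_*$ is invertible on the range of $Q$, and the inverse has norm at most $Ch^{-40}$.

Suppose now that $v$ is an $\alpha$-quasi-periodic solution of \eqref{eq:common} with $\|v\|=1$ and $|\omega^2-1|\le h^{41}$. We bound $\|Qv\|$ from above and from below.

Let $u=\L_*^{-1}Qv$. By \eqref{eq:reg}, $\|u\|_{H^s}\le Ch^{-40}$. Testing \eqref{eq:common} with the smooth field $\T u$, and using \eqref{eq:imitate} with $N=41$, gives
$$
0=\langle v,(A-m)\T u\rangle+(1-\omega^2)\langle v,m\T u\rangle=\langle v,\L_*u\rangle+O(h^{41}h^{-40})=\|Qv\|^2+O(h).
$$

On the other hand, $\|(A-I)v\|=\|(\omega^2m-I)v\|\le Ch$. Split the Fourier series of $v$ as $v=v_0+v_1$, where $v_0$ contains the wave vectors with $|p|^2\le2$. For $|p|^2>2$ the matrix $(A(p)-I)^{-1}$ has norm at most $1$, so $\|v_1\|\le Ch$. Moreover,
$$
\|(I-Q)v_0\|\le\frac19\|H_\phi v_0\|\le\frac{2+Cb}9\le\frac14.
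$$
Hence $\|Qv\|\ge1/2$ for small $h$. The two bounds are incompatible, and we obtain the following result.

\begin{prop}\label{prop:weak}
In both the acoustic and the electromagnetic case, and for every sufficiently small $h$, there is a smooth periodic real symmetric matrix field $m$, with $|m-I|\le Ch$, such that \eqref{eq:common} has no non-trivial quasi-periodic solution for $|\omega^2-1|\le h^{41}$.
\end{prop}

\subsection{Proof of Lemma \ref{lem:span}}\label{sub:span}

\noindent\textbf{The polynomials $J(q,T)$ span $\V$.} The formula $(\Lambda,P)=\tr[\Lambda(\p_K)P](0)$ defines an inner product on $\V$. Suppose that $\Lambda\in\V$ is orthogonal to every $J(q,T)$. The two terms defining $J(q,T)$ are exchanged by the map $P(K)\mapsto\overline{P(-K)}$, which fixes $\Lambda$. They therefore contribute equally to $(\Lambda,J(q,T))$, and so
$$
\tr\big[\Lambda(\p_p)\,T^*\Pi(p)T\big]=0\qquad\text{for all }p\ne0\text{ and all }T.
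$$
Since $\Pi$ is bounded, the left-hand side defines a tempered distribution on $\R^3$. It is supported at the origin, so its Fourier transform is a polynomial.

Away from the origin, the Fourier transform of $\Pi$ is a non-zero constant times
$$
\nabla\nabla^T|x|^{-1}=|x|^{-5}R(x),\qquad R(x)=3xx^T-|x|^2I.
$$
Thus $|x|^{-5}\tr[\Lambda(ix)T^*R(x)T]$ agrees with a polynomial for $x\ne0$. As $|x|^5$ is not a rational function, it follows that
$$
\tr[\Lambda(ix)T^*R(x)T]=0\qquad\text{for all }x\text{ and }T.
$$
The matrices $T$ form a complex vector space. By polarization, $\tr[\Lambda(ix)T_1^*R(x)T_2]=0$ for all symmetric $T_1,T_2$. Choosing $T_1=yy^T$ and $T_2=zz^T$ with $y,z\in\R^3$ gives
$$
\big(y\cdot R(x)z\big)\big(z\cdot\Lambda(ix)y\big)=0.
$$
The first factor is a non-zero polynomial in $(x,y,z)$, so the second vanishes identically. Hence $\Lambda=0$.

\medskip
\noindent\textbf{An isotropic positive combination.} Let $\mathcal C$ be the convex cone generated by the $J(q,T)$. It spans $\V$, so it has non-empty interior. The group $O(3)$ acts on $\V$ by $(U\cdot P)(K)=UP(U^TK)U^T$. Since $U\cdot J(q,T)=J(Uq,UTU^T)$, this action preserves $\mathcal C$ and its interior. The average over $O(3)$ of an interior point is therefore an invariant interior point $P_0$.

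An invariant matrix polynomial has the form $f_1(|K|^2)I+f_2(|K|^2)KK^T$. For $j\ge1$ we have $A(K)^j=|K|^{2j-2}A(K)$ and $B(K)^j=|K|^{2j-2}B(K)$. Hence $P_0$ can be written as in (ii).

Choose finitely many generators which span $\V$. After subtracting a small positive multiple of their sum from $P_0$, we remain in $\mathcal C$. Hence
$$
P_0=\sum_i\gamma_iJ(q_i,T_i),\qquad\gamma_i>0,
$$
with a finite family that spans $\V$. If the $q_i$ are moved slightly, the family still spans $\V$, and the identity can be restored by a small change of the $\gamma_i$. We may thus assume that the $q_i$ are rational and that $q_i\ne\pm q_j$ for $i\neq j$. Replacing $T_i$ by $\sqrt{\gamma_i}\,T_i$ completes the proof. \qed

\section{Bandgaps and localized modes in two-phase crystals}\label{sec:two}

\subsection{Existence of a complete bandgap}

It remains to build the media above from two given isotropic materials. We can now state the main result.

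\begin{thm}\label{thm:main}
Let two materials be given, in one of the following situations:
\begin{itemize}
\item[(i)] $d=3$, and the materials are dielectrics with $\epsilon_1\ne\epsilon_2$;
\item[(ii)] $d=3$, and the materials are fluids with $(\rho_1,\kappa_1)\ne(\rho_2,\kappa_2)$;
\item[(iii)] $d\ge2$, and the materials are fluids with $\kappa_1\ne\kappa_2$.
\end{itemize}
Then there is a two-phase crystal made of these materials which has a complete bandgap $[\omega_-,\omega_+]$, with $0<\omega_-<\omega_+$. In a period cube, each phase can be taken to be a finite union of cubes. In cases (i) and (ii), if the contrast $\eta$ is smaller than an absolute constant, one can achieve
$$
\omega_+/\omega_-\ge1+\eta^{124}.
$$
\end{thm}

\begin{proof}
In each case we first exhibit a smooth periodic medium which has a gap and is an $H$-limit of two-phase crystals.

\emph{Dielectrics.} Apply \eqref{eq:ball} with $\{a_1,a_2\}=\{\epsilon_1,\epsilon_2\}$, and take $m$ from Proposition \ref{prop:weak}. For small $h$, the permittivity $\epsilon=\bar am$ takes values in $G_{1/2}$. It has the gap $|\bar a\omega^2-1|\le h^{41}$. For small $\eta$, \eqref{eq:ball2} allows $h=c\eta^3$, and then $h^{41}\ge\eta^{124}$.

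\emph{Fluids with $d=3$ and $\rho_1\ne\rho_2$.} Take $\{a_1,a_2\}=\{1/\rho_1,1/\rho_2\}$ and $\theta=1/2$. Put $\rho^{-1}=\bar am^{-1}$, and let $1/\kappa$ be the constant $(1/\kappa_1+1/\kappa_2)/2$. For small $h$, $\rho^{-1}$ takes values in $G_{1/2}$. By Proposition \ref{prop:weak}, this medium has the gap $|\omega^2/(\bar a\kappa)-1|\le h^{41}$. Again we can take $h=c\eta^3$ when $\eta$ is small.

\emph{Fluids with $\kappa_1\ne\kappa_2$.} Here the variables can be separated directly, as in \cite{dfg}. Take $\phi$ from Lemma \ref{lem:1d}, and $\lambda_0\in[1,1+b]$ with $\dist(\lambda_0,\Sigma_d)\ge cb^{3d+1}$. Put
$$
n(x)=\lambda_0-\sum_{j=1}^d\big(\phi(x_j)^2+\phi'(x_j)\big).
$$
Then $|n-1|\le Cb$, and the spectrum of $-\Delta-n$ is contained in $\Sigma_d-\lambda_0$. Hence $\Delta u+\omega^2nu=0$ has no non-trivial quasi-periodic solution for $|\omega^2-1|\le cb^{3d+1}$.

Define the volume fraction $\theta(x)$ of the first material by
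$$
\frac{\theta(x)}{\kappa_1}+\frac{1-\theta(x)}{\kappa_2}=\frac{n(x)}2\Big(\frac1{\kappa_1}+\frac1{\kappa_2}\Big),
$$
and let $1/\kappa$ be this common value. For small $b$, $\theta$ is uniformly close to $1/2$. If $\rho_1\ne\rho_2$, take $\rho^{-1}=\bar aI$, which is allowed by \eqref{eq:ball}. If $\rho_1=\rho_2$, the density is constant anyway, and we only need $0<\theta<1$. In that case $b=c\eta$ is allowed, and for $d=3$ the gap has relative width at least $c\eta^{10}\ge\eta^{124}$ when $\eta$ is small.

\emph{Passage to two phases.} Apply Theorem \ref{thm:G} in a period cube and extend periodically. (If $\rho_1=\rho_2$, any indicator functions converging weakly-$*$ to $\theta$ will do.) We obtain two-phase crystals which converge to the smooth medium in the sense of Lemma \ref{lem:stable}. By that lemma, all but finitely many of them have the same closed interval as a bandgap. Finally, fix one of them, approximate its set $\Omega$ in measure by finite unions of cubes of a grid, and apply Lemma \ref{lem:stable} once more.
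\end{proof}

\begin{rmk}
The bubbly crystals of \cite{defect} have $\rho_1/\rho_2=\kappa_1/\kappa_2=\delta$, with $\delta$ small. Theorem \ref{thm:main} gives a complete gap for every $\delta\ne1$, in two and in three dimensions. The price is paid in the geometry. The period of the crystals above is a large number of wavelengths, of order $h^{-12}$ in Proposition \ref{prop:weak}, so their gaps are far from subwavelength.
\end{rmk}

\begin{rmk}
For dielectrics, the min-max principle shows that all the Bloch frequencies lie within a factor $1+O(\eta)$ of those of a homogeneous medium. Hence $\omega_+/\omega_-\le1+C\eta$ for small $\eta$, whatever the geometry. The largest possible relative gap thus lies between two powers of the contrast. We have not tried to optimize the exponent $124$.
\end{rmk}

\subsection{Localized modes}

\begin{cor}\label{cor:cavity}
Take a crystal given by Theorem \ref{thm:main}, and an open interval $F\subset[\omega_-,\omega_+]$. Fill a ball of radius $R$ with one of the two materials. If $R$ is large enough, the resulting medium has an eigenfrequency in $F$, and the corresponding mode decays exponentially.
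\end{cor}

\begin{proof}
The argument is that of \cite{figotinklein}. Let $\omega$ be the midpoint of $F$, and let $M$ be the operator \eqref{eq:M} for the medium with the defect. A plane wave of frequency $\omega$ in the filling material, cut off inside the ball, gives a field $U$ with $\|(M-\omega)U\|\le CR^{-1}\|U\|$. So $\sigma(M)$ meets $F$ when $R$ is large. A change of the coefficients in a bounded set creates only isolated eigenvalues in a gap, and their eigenfunctions decay exponentially \cite{figotinklein,kleinkoines}.
\end{proof}

\subsection{Crystals with infinitely many bandgaps}

Fix the period $L=1$. The measurable subsets of the unit cube, identified up to null sets, form a complete metric space $\mathcal X$, in which the distance is the measure of the symmetric difference. Each element of $\mathcal X$ defines a two-phase crystal.

\begin{thm}\label{thm:infinite}
In each of the cases (i)--(iii) of Theorem \ref{thm:main}, the crystals whose spectrum has infinitely many gaps contain a dense $G_\delta$ subset of $\mathcal X$.
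\end{thm}

\begin{proof}
Let $\mathcal X_j$ be the set of crystals having a non-propagating frequency larger than $j$. It is open by Lemma \ref{lem:stable}. The spectrum is closed and unbounded, so every crystal in $\bigcap_j\mathcal X_j$ has infinitely many gaps. By Baire's theorem, it suffices to show that each $\mathcal X_j$ is dense.

Rescale the crystal of Theorem \ref{thm:main} to have period $1$, and denote its gap again by $[\omega_-,\omega_+]$. Scaled by a further factor $1/n$, with $n\in\mathbb N$, it has the gap $[n\omega_-,n\omega_+]$. Let $\Omega\in\mathcal X$ and $0<\ell<1/8$. Define $\Omega_n$ to agree with this scaled crystal within distance $2\ell$ of the faces of the unit cube, and with $\Omega$ elsewhere. The distance from $\Omega_n$ to $\Omega$ is at most $4d\ell$.

Let $F_n$ be the middle third of $[n\omega_-,n\omega_+]$, and let $M$ be the operator for $\Omega_n$. For $\omega\in F_n$, the inequality assumed in Lemma \ref{lem:wall} holds with $g=n(\omega_+-\omega_-)/3$. Take $r=d$ in that lemma. For large $n$, every propagating frequency in $F_n$ lies within $C_\ell n^{-d}$ of an eigenvalue of $M_{\rm per}$ in $[n\omega_-,n\omega_+]$. There are at most $Cn^d$ such eigenvalues.

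The propagating frequencies in $F_n$ therefore have measure bounded independently of $n$, while the length of $F_n$ is proportional to $n$. Hence $\Omega_n\in\mathcal X_j$ for large $n$. Since $\ell$ was arbitrary, $\mathcal X_j$ is dense.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that complete bandgaps, and the cavities they support, need no minimal contrast, either for sound or for light in three dimensions. The thresholds seen in computations therefore reflect restrictions on the period, the geometry or the detectable width of the gap. The construction is not a practical design: its gaps are very narrow, its period is long, and we have not estimated the size of its finest features.

Several questions remain open. The first is the exact order of the widest gap as the contrast tends to zero, together with the smallest period at which a gap can open. The proofs do not cover elastic waves, or two-dimensional fluids with equal bulk moduli. Finally, Theorem \ref{thm:infinite} uses structure at arbitrarily small scales. It does not decide whether a crystal with smooth interfaces, such as a lattice of circular bubbles at fixed contrast, has only finitely many gaps.

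\end{document}
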